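\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}[theorem]
\setlist[enumerate]{label=(\alph*)}
\newcommand{\join}{\mathsf{join}}
\newcommand{\extend}{\mathsf{extend}}

\title{Finding all allowed edges of a graph in near-linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An edge of a graph is allowed if it lies in some maximum matching. In a bipartite graph, a single maximum matching suffices to find all allowed edges in linear time. Tassa asked for a counterpart in general graphs, where the best published bounds are $O(nm)$ deterministically and matrix multiplication time with randomisation.

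We give a deterministic algorithm that finds all allowed edges of any graph in time $O(m\log^7 n)$, given one maximum matching. It models every maximal barrier of a growing subgraph by a digraph, and updates these digraphs by local dominator computations. As applications, we compute in near-linear time the canonical partition of an elementary graph from one perfect matching, and the set of edges of a bidirected graph that lie on cycles.
\end{abstract}
\maketitle

\section{Introduction}

An edge of a graph $G$ is \emph{allowed} if some maximum matching of $G$ contains it. Much of structural matching theory, including ear decompositions and the study of the perfect matching polytope, begins by discarding the edges that are not allowed \cite{LP}. We study how quickly these edges can be identified. Throughout, $G$ is a simple graph with $n$ vertices and $m$ edges. We assume that it has no isolated vertices, so that $n\le 2m$.

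For bipartite graphs the answer is well known. A perfect matching turns the graph into a digraph, and the allowed edges can be read off from the strong components. More generally, one maximum matching suffices to find all allowed edges in linear time \cite{Tassa}. At the end of that paper, Tassa asked whether one known maximum matching can be used in a similar way in non-bipartite graphs.

For general graphs, the randomised algorithms of Rabin and Vazirani \cite{RV} and Cheriyan \cite{Cheriyan} invert the Tutte matrix and take time $\tilde O(n^\omega)$, where $\omega$ is the exponent of matrix multiplication. Carvalho and Cheriyan \cite{CC} gave deterministic $O(nm)$ algorithms for this problem and for computing the canonical partition of an elementary graph, and noted that no faster deterministic algorithm was known for either. To our knowledge these are still the best published bounds, even when a maximum matching is supplied. Linear time was known for deciding whether a given perfect matching is unique \cite{GKT}. Meanwhile, a single maximum matching can be found deterministically in time $O(m\sqrt n)$ \cite{MV,Gabow}, and recent preprints give randomised algorithms with running times $n^{2+o(1)}$ \cite{LLZ} and $m^{1+o(1)}$ \cite{OpenAI}.

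Our main result answers Tassa's question with a bound that is optimal up to logarithmic factors.

\begin{theorem}\label{thm:main}
Given a graph and one of its maximum matchings, all allowed edges can be found deterministically in time $O(m\log^7 n)$.
\end{theorem}
\noindent
Thus finding all allowed edges is essentially no harder than finding one maximum matching. From scratch, it takes deterministic time $O(m\sqrt n)$ using \cite{MV}, and randomised time $m^{1+o(1)}$ using \cite{OpenAI}. On the way we also settle the second problem of Carvalho and Cheriyan.

\begin{theorem}\label{thm:partition}
Given an elementary graph and one of its perfect matchings, the canonical partition can be found deterministically in time $O(m\log^5 n)$.
\end{theorem}
\noindent
We have not tried to optimise the powers of $\log n$.

\subsection{Overview of the proof}
Our starting point is the structure theorem of Abrishami, Bowler, Jo\'o, Reich and Tao \cite{ABJRT} for rooted bidirected graphs. They show that each part away from the root whose edges can be traversed in both directions is entered through a single edge. Contracting these parts leaves a digraph, the skeleton, to which theorems about digraphs can be applied. For matchings, the contracted parts are the blossoms of Edmonds \cite{Edmonds}, and the inner vertices of his search form a barrier.

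We apply algorithms for digraphs to skeletons in the same spirit. One skeleton says nothing about the edges inside the contracted parts, and computing one for every root costs order $nm$. Instead, we grow an elementary graph $H$ by ears, refining its canonical partition as in \cite{CC}, and keep the skeletons of all its classes at once. A new edge splits a class along the top level of a dominator tree of its skeleton. We find this split without looking at the largest part, so the total work is near-linear. This yields one elementary component. The other components may be deeply nested, and we reach them by a binary search along an alternating path that acts as a balanced separator.

\subsection{Structure of the paper}
Section~\ref{sec:prelim} collects facts about barriers and Edmonds' search. In Section~\ref{sec:skeleton} we describe how skeletons change when an edge or an ear is added, and in Section~\ref{sec:maintain} we turn this description into a data structure. We prove Theorem~\ref{thm:partition} in Section~\ref{sec:grow} and Theorem~\ref{thm:main} in Section~\ref{sec:all}. Section~\ref{sec:bidirected} contains the application to bidirected graphs.

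\section{Preliminaries and notation}\label{sec:prelim}

We follow \cite{LP} for matching theory and work on a word RAM. Auxiliary graphs may have parallel edges. Unless stated otherwise, every graph comes with a perfect matching $M$, and `alternating' refers to $M$. We write $v'$ for the mate of $v$ and put $X':=\{v':v\in X\}$. A vertex set $X$ is \emph{closed} if $X'=X$.

The \emph{elementary components} of $G$ are the components of the subgraph formed by its allowed edges, and $G$ is \emph{elementary} if it has only one. A graph is \emph{factor-critical} if deleting any one vertex leaves a graph with a perfect matching.

\subsection{Barriers}
A set $X\subseteq V(G)$ is a \emph{barrier} if $G-X$ has exactly $|X|$ odd components. It is \emph{full} if every component of $G-X$ is factor-critical. We say that $X$ \emph{separates} $u$ and $v$ if they lie in different components of $G-X$.

\begin{lemma}\label{lem:barrier}
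A set $X$ is a barrier if and only if $X\cap X'=\emptyset$ and $X$ separates any two vertices of $X'$. In this case, write $K_s$ for the component of $G-X$ containing $s'$, for $s\in X$. Then the following holds:
\begin{enumerate}
\item the $K_s$ are the odd components of $G-X$, and the even components are closed;
\item every perfect matching has exactly one edge leaving each $K_s$, and has no edge inside $X$ or leaving an even component;
\item once an alternating path has arrived in $X$ along an edge not in $M$, it visits only vertices of $X$ and odd components, and it enters each $K_s$ along $ss'$.
\end{enumerate}
Moreover, for distinct $u,v$, the graph $G-u-v$ has no perfect matching if and only if some barrier contains both $u$ and $v$.
\end{lemma}
\begin{proof}
A component of $G-X$ is odd exactly if it contains an odd number of vertices of $X'$. This gives the characterisation and (a), and (b) follows by counting. For (c), a path arriving at $s\in X$ along an edge not in $M$ continues along $ss'$. This is the only edge of $M$ leaving $K_s$, so the path can only return to $X$ along an edge not in $M$. The last assertion is Tutte's theorem applied to $G-u-v$.
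\end{proof}
\noindent
By the characterisation, every single vertex forms a barrier. Also, if a subgraph $F$ has a perfect matching contained in $M$, then $X\cap V(F)$ is a barrier of $F$ for every barrier $X$ of $G$. By (b), a nonempty barrier of an elementary graph leaves no even component.

\begin{theorem}[Kotzig, Lov\'asz; see {\cite[Section~5.2]{LP}}]\label{thm:KL}
The maximal barriers of an elementary graph $G$ partition $V(G)$, and each of them is full. Distinct vertices $u,v$ lie in different maximal barriers if and only if $G-u-v$ has a perfect matching.
\end{theorem}
\noindent
This partition is the \emph{canonical partition}, and we call its parts \emph{classes}.

\subsection{Searching}
We use the path-preserving depth-first version of Edmonds' search, due to Gabow and Tarjan \cite{GT}. Let $F$ be a graph with a matching that misses only one vertex $f$. The search labels $f$ \emph{outer}. It then reaches vertices in matched pairs, labelling one \emph{inner} and the other outer, and inner vertices may later become outer.

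The outer vertices are partitioned into \emph{blossoms}, which induce factor-critical subgraphs. Each blossom has one vertex that is not matched inside it, its \emph{base}. The bases are $f$ and the mates of the inner vertices. A blossom with more than one vertex is recorded as an odd cycle $B_0,\dots,B_{2k}$ of smaller blossoms or single vertices. Here $B_0$ contains the base, and $B_{2i-1}$ is joined to $B_{2i}$ by a matching edge.

\begin{theorem}[{\cite{GT}, \cite[Section~4]{Gabow}}]\label{thm:search}
The search takes time linear in the number of edges incident with reached vertices, and the following holds:
\begin{enumerate}
\item when it ends, every neighbour of an outer vertex is inner or lies in the same blossom;
\item if it is interrupted just after reaching a new outer vertex $x$, it provides an alternating $f$--$x$ path $P$ of even length such that the conclusion of (a) holds in $F-V(P)$.
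\end{enumerate}
\end{theorem}
\noindent
Assertion (b) is property (ii) of \cite[Section~4]{Gabow}, applied after attaching to $x$ a new unmatched vertex that $x$ scans first.

\begin{lemma}\label{lem:sweep}
In time $O(m)$ we can
\begin{enumerate}
\item extend a given barrier of $G$ to a full barrier; and
\item find an alternating path $P$ with $V(P)$ closed and a barrier $Z$ of $G-V(P)$ such that every component of $G-V(P)-Z$ has at most $n/2+1$ vertices.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a vertex $r$, label it inner, and search from $r'$ in $G-r$. Delete all labelled vertices and repeat until nothing is left. By Theorem~\ref{thm:search}(a), the inner vertices form a full barrier whose components are the blossoms. To extend a barrier $X$, run this procedure separately in each even component of $G-X$ and in each $G[V(K_s)\cup\{s\}]$, in the latter case starting with $r=s$. This proves (a).

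For (b), run the procedure on $G$ and interrupt it as soon as at least $n/2$ vertices are labelled. At most $n/2+1$ are labelled at that moment. Let $P$ be the path from Theorem~\ref{thm:search}(b), preceded by the current edge $rr'$, and let $Z$ be the set of inner vertices not on $P$. Every component of $G-V(P)-Z$ lies inside a blossom or consists of unlabelled vertices. The mates of the vertices of $Z$ lie in distinct blossoms, so $Z$ is a barrier of $G-V(P)$.
\end{proof}

A \emph{guide} towards $rr'\in M$ is a map $p\colon V(G)\setminus\{r,r'\}\to V(G)$ such that for every $v$ in its domain, the sequence $v,v',p(v),p(v)',p(p(v)),\dots$ is a path in $G$ ending in $\{r,r'\}$.

\begin{lemma}\label{lem:guide}
If $G/rr'$ is factor-critical, then a guide towards $rr'$ can be found in time $O(m\log n)$.
\end{lemma}
\begin{proof}
Searching from the contracted vertex makes $G/rr'$ a single blossom. Given a blossom $B$ and $x\in B$, we recursively construct an even alternating path from the base to $x$, together with a sequence of odd alternating ears, possibly closed, that extends this path to a spanning subgraph of $B$.

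Let $x\in B_j$. Lift the even arc from $B_0$ to $B_j$ of the recorded cycle to a path, using the recursively constructed paths through its blossoms, and add the ears of these blossoms. The other arc, which is the whole cycle if $j=0$, begins and ends with edges not in $M$. Lift it in the same way to an ear, and add the ears of its interior blossoms. Each blossom is treated once, and $B_j$ can be located by binary search in a suitable numbering of the vertices.

Taking $x$ to be the base gives an alternating ear decomposition of a spanning subgraph of $G/rr'$. Let $p(v)$ be the vertex following $v,v'$ on the ear that introduced $v$, taken as a vertex of $G$. The sequence starting at $v$ follows this ear to one of its ends and then continues along earlier ears, so it is a path.
\end{proof}

\section{The skeleton of a barrier}\label{sec:skeleton}

The \emph{skeleton} $D_S$ of a full barrier $S$ is the digraph on $S$ with an arc from $t$ to $s$ for every edge between $t\in S$ and $K_s$. We keep loops and parallel arcs.

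\begin{lemma}\label{lem:skeleton}
Let $S$ be a full barrier of $G$. Then the following holds:
\begin{enumerate}
\item an edge between $t\in S$ and $K_s$ is allowed if and only if $t$ is reachable from $s$ in $D_S$;
\item if $G$ is elementary, then $D_S$ is strongly connected; and
\item if $x\in K_a$ and $y\in K_b$ with $a\ne b$, and $u,v\in S$ are distinct, then $G-\{x,y,u,v\}$ has a perfect matching if and only if $D_S$ has two disjoint paths from $\{a,b\}$ to $\{u,v\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Contract every $K_s$ and delete the edges inside $S$, obtaining a bipartite graph $G_S$. As the $K_s$ are factor-critical, the perfect matchings of $G_S$ are exactly those induced by perfect matchings of $G$. Alternating cycles of $G_S$ correspond to directed cycles of $D_S$. This gives (a), and (b) follows.

In the same way, $G-\{x,y,u,v\}$ has a perfect matching if and only if $G_S-\{K_a,K_b,u,v\}$ has one. Taking the symmetric difference with $M$ shows that this happens exactly if the two paths in (c), which may be trivial, exist.
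\end{proof}

\subsection{Adding edges and ears}
Let $D$ be a strongly connected digraph with distinct vertices $a,b$. Add a source $\sigma$ with arcs to $a$ and $b$. A vertex $z$ of $D$ \emph{dominates} $s$ if every $\sigma$--$s$ path contains $z$. A \emph{gate} is a vertex dominated by no other vertex of $D$, and its \emph{territory} is the set of vertices it dominates. Thus the territories are the subtrees below $\sigma$ in the dominator tree, and they partition $V(D)$. Both $a$ and $b$ are gates, and every arc entering a territory from outside ends at its gate.

\begin{lemma}\label{lem:edge}
Let $H$ be elementary and let $x,y\in V(H)$ be distinct. Then $H+xy$ is elementary, and every class of $H$ that does not separate $x$ and $y$ is a class of $H+xy$.

Let $S$ be a class with $x\in K_a$, $y\in K_b$ and $a\ne b$. Then each territory $S_i$ of $(D_S,a,b)$ is a class of $H+xy$. If $z_i$ is its gate, the components of $(H+xy)-S_i$ are the $K_s$ with $s\in S_i\setminus\{z_i\}$ and one further component.
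\end{lemma}
\begin{proof}
Adding an edge preserves perfect matchings, so $H+xy$ is elementary and its partition refines that of $H$. A class that does not separate $x$ and $y$ remains a barrier, and hence remains a class.

Distinct $u,v\in S$ lie in different classes of $H+xy$ exactly if $H-\{x,y,u,v\}$ has a perfect matching. By Lemma~\ref{lem:skeleton}(c) and Menger's theorem, this happens exactly if no vertex dominates both $u$ and $v$, that is, if they lie in different territories.

For $s\in S_i\setminus\{z_i\}$ we have $s\notin\{a,b\}$, and all arcs into $s$ start in $S_i$. So $K_s$ is a component of $(H+xy)-S_i$. As $S_i$ is full, there is exactly one further component.
\end{proof}

\begin{lemma}\label{lem:ear}
Let $H$ be elementary and let $xy$ be an edge between different classes $S\ni x$ and $T\ni y$. Add a path $xv_1\dots v_{2k}y$ with new inner vertices, and add the edges $v_{2i-1}v_{2i}$ to $M$. The resulting graph is elementary. Its classes are $S\cup\{v_2,v_4,\dots,v_{2k}\}$, $T\cup\{v_1,v_3,\dots,v_{2k-1}\}$ and the other classes of $H$.
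\end{lemma}
\begin{proof}
As $xy$ is allowed, all edges of the path are allowed. Each listed set is a barrier. Indeed, deleting one of the two enlarged classes leaves the old components and $k$ single vertices, and deleting any other class leaves the path attached to the component containing $xy$. Finally, old vertices from different classes remain in different classes, since their perfect matchings from Theorem~\ref{thm:KL} extend along the path.
\end{proof}

\subsection{Finding the territories locally}
We now show that the heaviest territory need not be explored. The use of a budgeted search to find a path across a small directed cut is borrowed from \cite{CHILP}.

\begin{lemma}\label{lem:local}
Let $D$ be strongly connected with distinct vertices $a,b$. Suppose that each vertex $t$ has an integer weight $w(t)\ge1$, that its outgoing arcs can be listed with $w(t)$ queries, and that all weights, their sum and all in-degrees are known. Let $\Delta$ be the total weight outside a heaviest territory. With $O(\Delta)$ queries and in time $O(\Delta\log(2\Delta))$, we can list all gates and all territories but one. The listed territories have total weight $O(\Delta)$.
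\end{lemma}
\begin{proof}
We try the budgets $\delta=1,2,4,\dots$ in turn. Each attempt makes $O(\delta)$ queries, and we show that it succeeds if $\delta\ge\Delta$. If $D$ has total weight at most $2\delta$, we read all of it and compute its dominator tree \cite{LT}.

Otherwise, run a breadth-first search from $\sigma$, which first discovers both $a$ and $b$. Stop as soon as the discovered vertices have total weight $W>2\delta$. The vertices of $D$ whose subtrees in the search tree have weight greater than $W/2$ form a path $Q=q_1\dots q_\ell$ with $q_1\in\{a,b\}$. Give up if $Q$ is empty.

Put $j:=1$ and $R:=\{a,b\}\setminus\{q_1\}$. Process each vertex of $R$ once, treating every arc from it to a vertex $s$ as follows:
\begin{itemize}
\item if $s\notin Q$, add $s$ to $R$;
\item if $s=q_i$ with $i>j$, add $q_j,\dots,q_{i-1}$ to $R$ and put $j:=i$.
\end{itemize}
Give up as soon as $w(R)>\delta$.

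\begin{claim}
If $\delta\ge\Delta$, then the attempt does not give up.
\end{claim}
\begin{proof}
Let $S_1$ be a heaviest territory, let $z_1$ be its gate, and put $U:=V(D)\setminus S_1$. The discovered vertices of $S_1$ have weight at least $W-\delta>W/2$ and lie in the subtree of $z_1$. So $z_1=q_h$ for some $h$, and $q_i\in U$ for $i<h$.

For $i>h$, the subtree of $q_i$ has weight greater than $\delta$, so it meets $S_1$. It avoids $z_1$, and arcs from $U$ to $S_1$ end at $z_1$. Hence $q_i\in S_1$. It follows by induction that $R\subseteq U$ and $j\le h$ throughout, and so $w(R)\le\delta$.
\end{proof}

Suppose that an attempt finishes, and put $z:=q_j$. Every vertex of $R$ is reachable from $\sigma$ through $R$, and every arc leaving $R\cup\{\sigma\}$ ends at $z$. So $z$ dominates $V(D)\setminus R$, and reaches each vertex of this set within it. Contracting $V(D)\setminus R$ to $z$ therefore changes no gate, and changes no territory except the one containing $z$.

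We can construct the contracted digraph: it has an arc from $z$ to $s\in R$ exactly if the in-degree of $s$ exceeds the number of arcs from $R$ to $s$. It has size $O(\delta)$, and we compute its dominator tree.
\end{proof}

\section{Maintaining the canonical partition}\label{sec:maintain}

We consider an elementary graph $H$ that starts as a single edge and is changed by two operations.
\begin{itemize}
\item $\join(x,y)$, for distinct $x,y\in V(H)$, adds an edge $xy$. The exception is when $x$ and $y$ lie in the same class and no class separates them; then $H$ is left unchanged.
\item $\extend$ adds a path as in Lemma~\ref{lem:ear}.
\end{itemize}
The classes carry indices $1,2,\dots$. When a class splits, one part keeps its index and the other parts receive the next unused indices. We say that the vertices of these other parts are \emph{moved}.

\begin{theorem}\label{thm:structure}
The index of every vertex can be maintained explicitly during $q$ operations in total time $O(N\log^3N+q\log^2N)$, where $N\ge2$ bounds the final number of edges. The total number of moves is $O(N\log N)$.
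\end{theorem}
\begin{proof}
The main task is to find the classes that separate $x$ and $y$. We search a binary hierarchy of sets of classes and remember the outcomes by union--find, as in the equivalence test of Hopcroft and Karp \cite{HK}.

\smallskip\noindent\emph{The data.}
We keep a walk $L$ in $H$ that visits every vertex, starting with the initial edge. When a path $xv_1\dots v_{2k}y$ is added, we replace one occurrence of $x$ by $xv_1\dots v_{2k}\dots v_1x$. So each vertex $v$ occurs at most $w(v):=\deg_H(v)$ times. We store $L$ in an order-maintenance list \cite{DS}, which compares positions in constant time.

A dyadic interval $I=\{i2^h+1,\dots,(i+1)2^h\}$ is \emph{active} once all its indices are in use. Let $V_I$ be the union of the classes with index in $I$. An \emph{$I$-gap} is a maximal nonempty segment of $L$ avoiding $V_I$. For every active $I$ we store the occurrences of $V_I$ in a balanced search tree, so the $I$-gap containing a given occurrence is found in time $O(\log N)$. We also keep a union--find structure on the $I$-gaps, with the following invariant.
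\begin{itemize}
\item[$(*)$] If $u$ and $v$ occur in $I$-gaps of the same set, then no class with index in $I$ separates them.
\end{itemize}
Among vertices outside $V_I$, not being separated by such a class is an equivalence relation. Any two vertices of one gap are equivalent. Equivalent vertices stay equivalent, because $H$ only grows and no existing vertex enters $V_I$ once $I$ is active.

If $I$ consists of the index of a single class $S$, we require more. The sets must correspond exactly to the components of $H-S$, the set of $K_s$ is labelled $s$, and we store the in-degree of $s$ in $D_S$. We also store the list of vertices of $S$ and $w(S)$. Then each arc of $D_S$ at $t$ is obtained in time $O(\log N)$ by looking up the other end of an edge at $t$.

\smallskip\noindent\emph{Finding the separating classes.}
To perform $\join(x,y)$, partition the indices in use, other than those of $x$ and $y$, into $O(\log N)$ active intervals. Treat each such interval $I$ as follows.
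\begin{itemize}
\item If $|I|=1$, look up the components containing $x$ and $y$, and record the class if they differ.
\item If $|I|\ge2$, look up the sets containing an occurrence of $x$ and an occurrence of $y$. If they coincide, return. Otherwise treat both halves of $I$, and then unite the two sets.
\end{itemize}
By $(*)$, all separating classes are recorded. After the operation no class separates $x$ and $y$, so these unions respect $(*)$.

\smallskip\noindent\emph{Splitting a class.}
For each recorded class $S$, apply Lemma~\ref{lem:local} to $D_S$. Let $S_1,\dots,S_p$ be the territories, with gates $z_1,\dots,z_p$, where $S_1$ is the unlisted one. By Lemma~\ref{lem:edge} these are the new classes. We move the vertices of $U:=S\setminus S_1$ and update the data in four steps.

First, build the structure of each $S_i$ with $i\ge2$. A gap gets label $s$ if it lies in $K_s$ with $s\in S_i\setminus\{z_i\}$, and label $z_i$ otherwise. One query to the old structure of $S$ decides this.

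Second, delete the occurrences of $U$ from the trees of all active intervals containing the index of $S$. Whenever gaps merge, unite their sets. In the structure of $S_1$, also unite all sets labelled by a vertex of $U\cup\{z_1\}$ and all gaps containing a vertex of $U$, and label the result $z_1$. By Lemma~\ref{lem:edge}, the sets again correspond to the components.

Third, update the in-degrees. Only those of the gates change, and for $i\ge 2$ we recount them by scanning the edges at $S_i$. The new in-degree of $z_1$ is the sum of the old in-degrees of $z_1,\dots,z_p$, minus the number of edges between $U$ and $K_{z_1}\cup\dots\cup K_{z_p}$, plus the number of edges between $U$ and $S_1$. Scanning the edges at $U$ gives these numbers.

Fourth, build the structures of the newly active intervals of length at least two, putting each gap in a set of its own.

If $x$ and $y$ lie in different classes, the new edge also increases one in-degree in each of these two classes.

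\smallskip\noindent\emph{Adding a path.}
For $\extend$, only the intervals containing the index of $x$ or $y$ need attention; for all others the new occurrences join the gap of $x$. In the affected trees we insert the new occurrences of $V_I$. If this cuts the gap of $x$, the two pieces containing $x$ stay in its set. Every other new gap forms a new set. In the structures of the two enlarged classes, each such gap is a single occurrence of some $v_i$. There we unite the gaps of $v_i$ and label them $v_i'$. The in-degrees are updated edge by edge.

\smallskip\noindent\emph{Running time.}
Consider the potential $\Psi:=\sum_S w(S)\log_2w(S)\ge0$, summed over the classes. Each new edge increases $\Psi$ by $O(\log N)$. Splitting $S$ decreases $\Psi$ by at least the number $\Delta$ of Lemma~\ref{lem:local}, since every territory other than a heaviest one has weight at most $w(S)/2$. So these numbers $\Delta$ sum to $O(N\log N)$. This bounds the total weight of moved vertices, and hence the number of moves. The applications of Lemma~\ref{lem:local} cost $O(N\log^2N)$ in total.

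Let $W_i$ be the weight of class $i$ at its creation plus all later increments. Then $\sum_iW_i=O(N\log N)$. The structure of $I$ undergoes $O(\sum_{i\in I}W_i)$ insertions and deletions, and it creates $O(\sum_{i\in I}W_i)$ sets. Each index lies in $O(\log N)$ active intervals. Altogether there are $O(N\log^2N)$ tree updates and sets, and thus $O(N\log^2N)$ unions.

Every recursive call that branches performs a union. So there are $O(q\log N+N\log^2N)$ calls in total. Each call and each update takes time $O(\log N)$, which completes the proof.
\end{proof}

\section{Growing one elementary component}\label{sec:grow}

\begin{theorem}\label{thm:grow}
Let $rr'\in M$ be such that $G/rr'$ is factor-critical. In time $O(m\log^5n)$ we can find the vertex set $C$ of the elementary component containing $r$, and a partition of $C$ such that
\begin{enumerate}
\item every part is a barrier of $G$;
\item $G-u-v$ has a perfect matching whenever $u$ and $v$ lie in different parts; and
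\item every component of $G-C$ has all its neighbours in one part.
\end{enumerate}
\end{theorem}
\noindent
In particular, an edge with an end in $C$ is allowed if and only if it joins two different parts.

\begin{proof}
Compute a guide $p$ towards $rr'$. Starting from the edge $rr'$, we grow an elementary graph $H$ on a closed subset of $V(G)$, using Theorem~\ref{thm:structure}. Some edges of $H$, including all its edges in $M$, are \emph{genuine} edges of $G$. The others are \emph{shortcuts}. An \emph{ear} is an alternating path in $G$ between two distinct vertices of $H$ that has no inner vertex in $H$ and whose first and last edges are not in $M$. The \emph{anchor} of a vertex $v$ is the first of $v,p(v),p(p(v)),\dots$ that lies in $H$.

We also partition $V(H)$ into \emph{bundles}, subject to the following invariant.
\begin{itemize}
\item[$(**)$] Any two vertices of a bundle lie in the same class of $H$, and no class separates them in $H$.
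\end{itemize}
Whenever a vertex is added to $H$ or moved, it is put in a bundle of its own. Then both operations preserve $(**)$. Indeed, if $S$ splits and two vertices stay in $S_1$, then by Lemma~\ref{lem:edge} they lie in the same component for every other $S_i$. Shrinking another class, or adding new vertices to it, cannot separate them either.

Let $\Gamma$ be the following weighted graph on $V(G)$. Every edge of $G$ that is not a genuine edge of $H$ has weight $1$. For each $v\notin V(H)$ there is an edge $vp(v)$ of weight $0$. Each bundle is kept in a cyclic list, and consecutive vertices are joined by edges of weight $0$. So two vertices are connected by edges of weight $0$ exactly if their anchors lie in the same bundle. We maintain a minimum spanning forest of $\Gamma$ with the deterministic algorithm of Holm, de Lichtenberg and Thorup \cite{HDT}, which takes amortised time $O(\log^4n)$ per insertion or deletion of an edge.

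\begin{claim}\label{cl:ear}
If the ends of an edge $vw$ of weight $1$ have anchors $x\ne y$, then there is an ear $Q$ from $x$ to $y$. Given $x$ and $y$, it can be found in time $O(|Q|\log n)$.
\end{claim}
\begin{proof}
The guide provides alternating paths $x=c_0,c_1',c_1,\dots,c_k=v$ and $y=d_0,d_1',d_1,\dots,d_\ell=w$, where $p(c_i)=c_{i-1}$ and $p(d_j)=d_{j-1}$. They meet $H$ only in $x$ and $y$. If they are disjoint, then $vw\notin M$, and together with $vw$ they form an ear.

Otherwise they share an edge of $M$. Follow both paths from $x$ and $y$, taking turns, until some edge of $M$ has been traversed by both. Since every $c_i$ has anchor $x$ and every $d_j$ has anchor $y$, the paths traverse this edge in opposite directions. So their initial segments up to this edge combine to an ear.

In both cases this procedure takes $O(|Q|)$ steps. Each step is a level-ancestor query in the fixed forest defined by $p$.
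\end{proof}

While the spanning forest contains an edge $vw$ of weight $1$, we do the following. The anchors $x,y$ of $v,w$ lie in different bundles. We call $\join(x,y)$ and distinguish two cases.
\begin{description}
\item[If $x$ and $y$ lie in the same class] Now no class separates them, and we merge their bundles. The edge added by $\join$, if any, is a shortcut.
\item[If $x$ and $y$ lie in different classes] We compute the ear $Q$ of Claim~\ref{cl:ear}. If $Q$ is a single edge, we regard the edge added by $\join$ as this genuine edge. Otherwise that edge is a shortcut, and we add $Q$ by $\extend$, with genuine edges.
\end{description}

\begin{claim}\label{cl:sound}
At all times, $G^+:=G\cup H$ has the same barriers as $G$.
\end{claim}
\begin{proof}
Every barrier of $G^+$ is a barrier of $G$. For the converse, it suffices to show that no barrier $X$ of the current $G^+$ separates $x$ and $y$ when $\join(x,y)$ is called. Suppose that $X$ does. As $H$ is connected, $X\cap V(H)$ is nonempty, and it is a barrier of the elementary graph $H$. So every component of $H-X$ contains the mate of a vertex of $X\cap V(H)$.

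Hence $x\in K_s$ and $y\in K_t$ for distinct $s,t\in X\cap V(H)$, where $K_s,K_t$ are components of $G^+-X$. The ear from Claim~\ref{cl:ear} uses neither $ss'$ nor $tt'$. So it leaves $K_s$ along an edge not in $M$, and later enters $K_t$ without using $tt'$. This contradicts Lemma~\ref{lem:barrier}(c).
\end{proof}

When the loop ends, we output $C:=V(H)$ and the classes of $H$. If $u,v$ lie in different classes, then $H-u-v$ has a perfect matching, and hence so does $G^+-u-v$. By Claim~\ref{cl:sound} and Lemma~\ref{lem:barrier}, so does $G-u-v$. This proves (b). The genuine edges connect $C$ and join different classes, so $C$ lies in one elementary component of $G$.

At the end, the two ends of every edge of weight $1$ have anchors in the same bundle. So any path in $G$ that has its ends in $C$ and uses no genuine edge has both ends in the same bundle. Together with $(**)$ this proves (c).

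It also proves (a). Let $S$ be a class, and consider a path in $G-S$ between two vertices of $S'$. By $(**)$, each maximal subpath without genuine edges can be cut at its vertices in $C$ and replaced piece by piece with paths in $H-S$. This is impossible, as $S$ is a barrier of $H$. So $S$ is a barrier of $G$.

By (a) and (c), every component of $G-C$ is an even component left by a barrier. Hence no edge leaving $C$ is allowed, and $C$ is the whole elementary component.

It remains to bound the time. There are at most $m$ genuine edges, and the second case adds at most $m$ shortcuts. Each shortcut in the first case splits a class, so there are at most $n$ of these. Thus $N=O(m)$, and there are $O(m\log n)$ moves. Consequently $O(m\log n)$ bundles are ever created.

Every iteration merges two bundles or adds a genuine edge, so there are $O(m\log n)$ iterations. Every merge, move, new vertex and genuine edge changes $O(1)$ edges of $\Gamma$. Finding an anchor is a nearest-marked-ancestor query in a fixed forest, which takes time $O(\log^2n)$ using heavy paths. The total time is dominated by the $O(m\log n)$ updates of the spanning forest.
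\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:partition}]
Choose $rr'\in M$ and search in $G/rr'$ from the contracted vertex. The inner vertices form a barrier of $G$, and the blossom of the contracted vertex corresponds to an even component. As $G$ is elementary, this barrier is empty, so the blossom is all of $G/rr'$. Hence $G/rr'$ is factor-critical. Theorem~\ref{thm:grow} now gives $C=V(G)$, and by (a) and (b) its parts are the classes of $G$.
\end{proof}

\section{From one component to all components}\label{sec:all}

We first remove all elementary components that meet a full barrier. We call the remaining pieces \emph{towers}, after Lov\'asz's cathedral construction \cite{LP}; see Kita \cite{Kita} for the order in which elementary components are nested.

\begin{lemma}\label{lem:round}
Let $Z$ be a barrier of $G$. In time $O(m\log^5n)$ we can find a family of disjoint closed sets, the towers, and decide for every edge not inside a tower whether it is allowed. Moreover, for every tower $T$ the following holds:
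\begin{enumerate}
\item $T$ induces a connected subgraph of $G-Z$;
\item no edge leaving $T$ is allowed; and
\item every alternating path that meets $T$ meets it in a single subpath.
\end{enumerate}
\end{lemma}
\begin{proof}
Extend $Z$ to a full barrier $S$ by Lemma~\ref{lem:sweep}(a), and compute the strong components of $D_S$. By Lemmas~\ref{lem:barrier}(b) and~\ref{lem:skeleton}(a), this decides all edges incident with $S$.

For a component $K=K_s$ of $G-S$, let $G_K$ be obtained from $K$ by adding a vertex $\rho$ adjacent to every vertex of $K$ that is incident with an allowed edge leaving $K$. We match $\rho$ to $s'$. Every perfect matching of $G$ has exactly one edge leaving $K$. If this edge ends at $x\in K$, then the matching can be changed on $K-x$ to any perfect matching of $K-x$. So an edge of $K$ is allowed in $G$ if and only if it is allowed in $G_K$.

The graph $G_K/\rho s'$ has $K$ as a spanning subgraph and is therefore factor-critical. Apply Theorem~\ref{thm:grow} to $G_K$, obtaining a set $C_K$. The towers are the vertex sets of the components of the graphs $G_K-C_K$. The graphs $G_K$ have $O(m)$ edges in total, which gives the time bound, and (a) is clear.

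Let $T\subseteq V(K)$ be a tower, and let $S_T$ be the part of $C_K$ that contains all neighbours of $T$ in $G_K$. As $K$ is connected and $s'\notin T$, the part $S_T$ meets $K$. As $K$ is factor-critical, no barrier of $G_K$ contains both $\rho$ and a vertex of $K$. So $\rho\notin S_T$, and hence no edge from $T$ to $S$ is allowed.

Let $S^-$ be the set of vertices of $S$ that are not reachable from $s$ in $D_S$. For $t\in S^-$, all neighbours of $K_t$ lie in $S^-$. By Lemma~\ref{lem:skeleton}(a), an edge leaving $K$ ends in $S^-$ exactly if it is not allowed. We claim that $X:=S_T\cup S^-$ is a barrier of $G$.

The mate of each $t\in S^-$ lies in $K_t$, which is a component of $G-X$. Delete these components from $G-X$, and identify all remaining vertices outside $K$, including $s$, to one vertex $\rho$. The result is $G_K-S_T$, up to loops and parallel edges. Since $S_T$ is a barrier of $G_K$, the set $X$ also separates the mates of the vertices of $S_T$ from one another. This proves the claim.

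Now $T$ is an even component of $G-X$. So (b) and (c) follow from Lemma~\ref{lem:barrier}(b) and~(c).
\end{proof}

Recursing on the towers directly could take linearly many rounds. We use the path from Lemma~\ref{lem:sweep}(b) to choose the barriers $Z$. It is an alternating analogue of the separating paths obtained from ordinary depth-first search (see \cite{AA}).

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that the given matching is perfect. We may assume that $n\ge6$. Call a vertex set \emph{large} if it has more than $n/2+1$ elements. Compute $P$ and $Z$ as in Lemma~\ref{lem:sweep}(b).

We maintain a large closed set $T$, initially $V(G)$, such that no allowed edge leaves $T$ and $P$ meets $T$ in a subpath or not at all. An edge inside $T$ is then allowed in $G$ if and only if it is allowed in $G[T]$. In each round we apply Lemma~\ref{lem:round} to $G[T]$, with a barrier chosen as follows.
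\begin{description}
\item[If $P$ meets $T$] Use $\{u\}$, where $u$ is a middle vertex of the subpath of $P$ in $T$. By Lemma~\ref{lem:round}(a) and (c), every tower meets this subpath, if at all, in a subpath avoiding $u$. Such a subpath has at most half as many vertices.
\item[If $P$ avoids $T$] Use $Z\cap T$, which is a barrier of $G[T]$. Every tower is connected in $G-V(P)-Z$, so no tower is large.
\end{description}
We set aside all towers that are not large. At most one tower is large, and if there is one, it becomes the new $T$.

After $O(\log n)$ rounds no large tower is left. Every undecided edge now lies inside a tower that was set aside, and we treat these towers recursively. They are disjoint, each has at most $2n/3$ vertices, and no allowed edge leaves them. So the recursion has depth $O(\log n)$, and each level takes time $O(m\log^6n)$.

Now let the given matching be any maximum matching. Edmonds' search from the unmatched vertices finds, in linear time, the set $D$ of vertices missed by some maximum matching. Let $A$ be the set of neighbours of $D$ outside $D$, and let $C$ be the set of all other vertices. Every edge $uv$ with $u\in D$ is allowed: in a maximum matching missing $u$, replace the edge at $v$ by $uv$. By the Gallai--Edmonds theorem \cite[Theorem~3.2.1]{LP}, every maximum matching matches $A$ into $D$ and contains a perfect matching of $G[C]$. So no other edge incident with $A$ is allowed, and an edge of $G[C]$ is allowed in $G$ if and only if it is allowed in $G[C]$. We apply the first part of the proof to $G[C]$.
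\end{proof}

\section{Application: Cycles in bidirected graphs}\label{sec:bidirected}

A \emph{bidirected graph} is a loopless multigraph in which each end of each edge carries a sign $+$ or $-$. Its \emph{cycles} are the cycles of the multigraph whose two edges at each vertex have opposite signs there. In a digraph, the edges on cycles are found by computing the strong components. We obtain a counterpart for bidirected graphs, and here no matching has to be supplied.

\begin{corollary}
In a bidirected graph with $m$ edges and no isolated vertices, all edges that lie on cycles can be found deterministically in time $O(m\log^7m)$.
\end{corollary}
\begin{proof}
Replace each vertex $v$ by an edge $v^+v^-$, and attach every edge with sign $\alpha$ at $v$ to $v^\alpha$. The new edges form a perfect matching $M$, and the cycles of the bidirected graph correspond to the $M$-alternating cycles. An edge outside $M$ lies on such a cycle if and only if it is allowed. Keep one edge from each set of parallel edges and apply Theorem~\ref{thm:main}.
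\end{proof}
\noindent
Using the colour of an edge as its sign at both ends, we can likewise find all edges of a $2$-edge-coloured graph that lie on properly coloured cycles.

\section{Open questions}

Two questions remain. First, can the logarithmic factors in Theorem~\ref{thm:main} be removed? Most of them come from the dynamic spanning forest and the recursion on towers. A single depth-first search in the style of the algorithms for strong components might avoid both.

Second, Carvalho and Cheriyan \cite{CC} used their algorithms to construct an ear decomposition of a matching covered graph, by single and double ears, in time $O(nm)$. Our graph $H$ contains shortcuts, so its growth does not directly give such a decomposition. Can one be found in near-linear time from a perfect matching?

\begin{thebibliography}{99}
\bibitem{ABJRT} T.~Abrishami, N.~Bowler, A.~Jo\'o, F.~Reich and Q.~Tao, \emph{A structure theorem for rooted connectivity in bidirected graphs}, arXiv preprint, September 2025.
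\bibitem{AA} A.~Aggarwal and R.~J. Anderson, \emph{A random NC algorithm for depth first search}, Combinatorica 8 (1988), 1--12.
\bibitem{CC} M.~H. de Carvalho and J.~Cheriyan, \emph{An $O(VE)$ algorithm for ear decompositions of matching-covered graphs}, ACM Trans. Algorithms 1 (2005), 324--337.
\bibitem{CHILP} S.~Chechik, T.~D. Hansen, G.~F. Italiano, V.~Loitzenbauer and N.~Parotsidis, \emph{Faster algorithms for computing maximal 2-connected subgraphs in sparse directed graphs}, Proc. SODA, 2017.
\bibitem{Cheriyan} J.~Cheriyan, \emph{Randomized $\tilde O(M(|V|))$ algorithms for problems in matching theory}, SIAM J. Comput. 26 (1997), 1635--1655.
\bibitem{DS} P.~F. Dietz and D.~D. Sleator, \emph{Two algorithms for maintaining order in a list}, Proc. STOC, 1987.
\bibitem{Edmonds} J.~Edmonds, \emph{Paths, trees, and flowers}, Canad. J. Math. 17 (1965), 449--467.
\bibitem{Gabow} H.~N. Gabow, \emph{The weighted matching approach to maximum cardinality matching}, Fund. Inform. 154 (2017); arXiv:1703.03998.
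\bibitem{GKT} H.~N. Gabow, H.~Kaplan and R.~E. Tarjan, \emph{Unique maximum matching algorithms}, J. Algorithms 40 (2001), 159--183.
\bibitem{GT} H.~N. Gabow and R.~E. Tarjan, \emph{Faster scaling algorithms for general graph-matching problems}, J. ACM 38 (1991), 815--853.
\bibitem{HDT} J.~Holm, K.~de Lichtenberg and M.~Thorup, \emph{Poly-logarithmic deterministic fully-dynamic algorithms for connectivity, minimum spanning tree, 2-edge, and biconnectivity}, J. ACM 48 (2001), 723--760.
\bibitem{HK} J.~E. Hopcroft and R.~M. Karp, \emph{A linear algorithm for testing equivalence of finite automata}, technical report, Cornell University, 1971.
\bibitem{Kita} N.~Kita, \emph{A partially ordered structure and a generalization of the canonical partition for general graphs with perfect matchings}, arXiv:1205.3816.
\bibitem{LT} T.~Lengauer and R.~E. Tarjan, \emph{A fast algorithm for finding dominators in a flowgraph}, ACM Trans. Program. Lang. Syst. 1 (1979), 121--141.
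\bibitem{LLZ} G.~Z. Li, J.~Li and J.~Zhang, \emph{Maximum cardinality matching in $n^{2+o(1)}$ time}, arXiv:2610.40591.
\bibitem{LP} L.~Lov\'asz and M.~D. Plummer, \emph{Matching Theory}, North-Holland, 1986.
\bibitem{MV} S.~Micali and V.~V. Vazirani, \emph{An $O(\sqrt{|V|}\,|E|)$ algorithm for finding maximum matching in general graphs}, Proc. FOCS, 1980, 17--27.
\bibitem{OpenAI} OpenAI, \emph{Almost-linear-time maximum-cardinality matching in general graphs}, preprint, September 2026, \url{https://github.com/openai/math}.
\bibitem{RV} M.~O. Rabin and V.~V. Vazirani, \emph{Maximum matchings in general graphs through randomization}, J. Algorithms 10 (1989), 557--567.
\bibitem{Tassa} T.~Tassa, \emph{Finding all allowed edges in a bipartite graph}, arXiv:1107.4711; journal version in Theoret. Comput. Sci. 423 (2012), 50--58.
\end{thebibliography}

\end{document}
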